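\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\bar\partial}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\x}{\mathbf x}
\newcommand{\LL}{\mathcal L}
\newcommand{\NN}{\mathcal N}
\newcommand{\VV}{\mathcal V}
\newcommand{\BB}{\mathcal B}
\newcommand{\II}{\mathcal I}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Prescribed singularities for LLG]{Prescribed singularities with quantized rates and their stability for the Landau--Lifshitz--Gilbert equation in dimension two}
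\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Landau--Lifshitz--Gilbert equation from $\R^2$ into $S^2$ with any positive damping. Given distinct points $q_1,\dots,q_N$, times $T_1,\dots,T_N>0$ and integers $k_1,\dots,k_N\ge1$, we construct smooth initial data whose solution is singular exactly at the points $(q_j,T_j)$, with
\[
\sup_{\text{near }q_j}|\nabla u(\cdot,t)|\sim (T_j-t)^{-k_j}|\ln(T_j-t)|^{\frac{2k_j}{2k_j-1}}\qquad\text{as }t\uparrow T_j .
\]
The times need not be small or equal. We also prove that these singularities persist on a smooth manifold of $H^2$ data of codimension $2\sum k_j-n_*$, where $n_*$ is the number of distinct times. Existence for $k_j=1$ and one common small time is due to Wei, Zhang and Zhou, who conjectured that this type of blow-up is stable in finite codimension.
\end{abstract}
\maketitle

\section{Introduction and main results}

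\subsection{Introduction}
We study the Landau--Lifshitz--Gilbert equation (LLG)
\begin{equation}\label{LLG}
u_t=a(\Delta u+|\nabla u|^2u)-b\,u\wedge\Delta u,\qquad u(\cdot,0)=u_0:\R^2\to S^2,
\end{equation}
with $a^2+b^2=1$ and $a>0$. The case $a=1$ is the harmonic map flow (HMF), and the excluded case $a=0$ is the Schr\"odinger map flow (SMF). The energy $E[u]=\frac12\int|\nabla u|^2$ is scale invariant and decreases along the flow. On a closed surface, Struwe \cite{St} for HMF and Guo and Hong \cite{GH} for LLG constructed weak solutions with finitely many singular points in space-time. It is natural to ask which singular points can occur, at which rates, and how stable they are.

For HMF, the first finite-time singularity was found by Chang, Ding and Ye \cite{CDY}. Van den Berg, Hulshof and King \cite{BHK} formally derived the scales $\mathsf r_k(T-t)$, where
\[
\mathsf r_k(\tau)=\tau^k|\ln\tau|^{-\frac{2k}{2k-1}},\qquad k=1,2,\dots,
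\]
and Rapha\"el and Schweyer \cite{RS1,RS2} realized all of them in the corotational class. Without symmetry, D\'avila, del Pino and Wei \cite{DPW} obtained simultaneous blow-up at $N$ points with $k=1$ in a short time. They proved codimension one stability for $N=1$ and stated the codimension $2N-1$ for general $N$.

For equivariant SMF, the case $k=1$ is due to Merle, Rapha\"el and Rodnianski \cite{MRR}. Recently Jendrej, Xu, Yuan and Zhao \cite{JXYZ} obtained every $k$, on a set of data of codimension $2k-1$ in a parametrized sense.

For LLG, van den Berg and Williams \cite{BW} predicted that equivariant blow-up has codimension one, and Xu and Zhao \cite{XZ} constructed equivariant solutions with $k=1$. The closest result to ours is the theorem of Wei, Zhang and Zhou \cite{WZZ}. For any $N$ points and any sufficiently small $T$, it gives a solution which blows up at all these points at time $T$ with $k=1$. In the remark following that theorem they leave stability open, and conjecture that the blow-up persists on a manifold of higher codimension.

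\subsection{Main results}
Identify $\R^2$ with $\C$. Let
\[
W(y)=\frac{(2y,\,|y|^2-1)}{1+|y|^2},\qquad U_\infty=W(\infty)=(0,0,1),
\]
and let $Q_\gamma$ be the rotation by $\gamma$ about the third axis.

A \emph{solution with finite singular set $\mathcal S$} is a weak solution with non-increasing energy such that $u-U_\infty\in L^\infty_tH^2_x\cap L^2_tH^3_x$ outside every neighborhood of $\mathcal S$. It is smooth off $\mathcal S$ for $t>0$, and up to the first singular time it is the usual strong solution. A point $(q,T)\in\mathcal S$ is a \emph{singularity of order $k$} if there are a harmonic map $\mathsf U$ of degree $\pm1$, points $x(t)\to q$ and a ball $B$ centered at $q$ such that $\mathsf U^t=\mathsf U\big((\cdot-x(t))/\mathsf r_k(T-t)\big)$ satisfies, as $t\uparrow T$,
\[
u(t)-\mathsf U^t+\mathsf U(\infty)\to u(T)\ \text{ in }H^1\cap L^\infty(B),\qquad
\mathsf r_k(T-t)\,\|\nabla(u(t)-\mathsf U^t)\|_{L^\infty(B)}\to0 .
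\]

\begin{theorem}\label{thm1}
Let $a>0$ and $a^2+b^2=1$. Let $q_1,\dots,q_N\in\R^2$ be distinct. For each $j$ choose a time $T_j>0$, an integer $k_j\ge1$, a phase $\gamma_j^*\in\R$, and an orientation $\iota_j(y)=y$ or $\iota_j(y)=\bar y$. Let $T^*>\max T_j$ and $\varepsilon_0>0$.

There is a solution of \eqref{LLG} on $[0,T^*]$ with $u_0-U_\infty\in C_c^\infty$ whose singular set is $\{(q_j,T_j)\}_{j=1}^N$, the $j$-th singularity being of order $k_j$. It has the form
\[
u=U_\infty+\sum_{j:\,T_j>t}\big(U^{[j]}-U_\infty\big)+\Phi_{\rm per},\qquad
U^{[j]}=Q_{\gamma_j(t)}W\Big(\frac{\iota_j(x-x_j(t))}{\la_j(t)}\Big),
\]
with $\|\Phi_{\rm per}(t)\|_{L^\infty}+\|\nabla\Phi_{\rm per}(t)\|_{L^2}\le\varepsilon_0$ for all $t$. For some $\kappa_j>0$ and $c>0$, as $\tau=T_j-t\downarrow0$,
\begin{gather}
\la_j(t)e^{i\gamma_j(t)}=\kappa_je^{i\gamma_j^*}\,\mathsf r_{k_j}(\tau)\big(1+O(|\ln\tau|^{-3/4})\big),\label{rate}\\
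\la_j(t)^{-1}|x_j(t)-q_j|+\la_j(t)\|\nabla(u-U^{[j]})(t)\|_{L^\infty(B_c(q_j))}=O(\tau^c).\label{fine}
\end{gather}
\end{theorem}

Let $\mathcal D$ be the Hilbert manifold of maps $u:\R^2\to S^2$ with $u-U_\infty\in H^2(\R^2)$, and let $n_*$ be the number of distinct values among $T_1,\dots,T_N$.

\begin{theorem}\label{thm2}
The datum $u_0$ constructed in Theorem \ref{thm1} lies on a $C^\infty$ submanifold $\mathcal M\subset\mathcal D$ of codimension
\[
2(k_1+\dots+k_N)-n_*
\]
with the following property. Each $\tilde u_0\in\mathcal M$ generates a solution on $[0,T^*]$ with exactly $N$ singular points $(\tilde q_j,\tilde T_j)$, of orders $k_j$. These points depend smoothly on $\tilde u_0$, and $\tilde T_i=\tilde T_j$ whenever $T_i=T_j$.
\end{theorem}

Taking $k_j=1$ and $T_j=T$ gives the stability conjectured in \cite{WZZ}.

\begin{corollary}
For any $N$ distinct points and any $T>0$ there is a solution which blows up at exactly these points at time $T$, with $\|\nabla u(t)\|_{L^\infty}\sim(T-t)^{-1}|\ln(T-t)|^2$ as $t\uparrow T$. Simultaneous blow-up at $N$ points with this rate persists on a smooth manifold of codimension $2N-1$.
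\end{corollary}

\begin{remark}
\begin{enumerate}
\item The energy $E[u_0]$ can be taken arbitrarily close to $4\pi N$, which is the energy lost at the singularities.
\item The construction is independent of \cite{WZZ}. Theorem \ref{thm2} concerns the solutions built here. For $k_j=1$ they have the same profile and rate as those of \cite{WZZ}, but we do not claim that they coincide with them.
\item For $N=1$ the codimension $2k-1$ agrees with \cite{BW,DPW,JXYZ}. We do not prove the converse statement that every nearby datum with the same singularities lies on $\mathcal M$.
\item The estimates are not uniform as $a\downarrow0$.
\end{enumerate}
\end{remark}

\subsection{Strategy and novelties in the construction}
We use the inner--outer gluing method of \cite{CPM,DPW}. The coupling of scale and phase into one complex parameter $p$, governed by a non-local equation, also comes from \cite{DPW}. Two further ideas are borrowed. The first is the factorization of the linearized operator and the repulsivity of its conjugate, as in \cite{RSt,RS1}. The second is the subtraction of Taylor polynomials \cite{CZ}, by which the outer solution is made to vanish to a prescribed order. Such vanishing was used to produce several rates for semilinear heat equations in \cite{ZZ,WYZZ}.

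Three features of the proof allow us to treat all rates and to obtain smooth dependence on the data.

\subsubsection{A meromorphic ansatz}
In a stereographic coordinate LLG is a semilinear equation with the constant principal part $\partial_t-(a-ib)\Delta$, and a bubble is a pole $p/z$. Our ansatz preserves the fact that each spatial nonlinear term contains a $\db$-derivative. Sharp spatial estimates are therefore needed only for $\db$-derivatives.

\subsubsection{A damped inner problem}
We add a large damping term to the inner problem and pass the resulting error to the outer problem. Energy estimates then treat all angular modes together, without orthogonality conditions.

\subsubsection{An explicit reduced equation}
Let $\beta(t)$ be the $\db$-derivative of the outer solution at the pole. To leading order,
\[
\dot p\,\ln\frac{T-t}{|p|^2}=4(a-ib)\beta,\qquad
4(a-ib)\beta=-k(T-t)^{k-1}\int_t^T\frac{p(t')\,dt'}{(T-t')^{k+1}} .
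\]
This system produces the scale $\mathsf r_k$, and it is a contraction on corrections which are logarithmically smaller.

\subsection{Main steps of the construction}
Section \ref{s:glue} sets up the ansatz and estimates the nonlinear terms. Section \ref{s:out} solves the outer problem. Section \ref{s:red} constructs a right inverse of the linearized operator and a first approximation. Both theorems are proved in Section \ref{s:end}. The inner problem is solved in Section \ref{s:in}. We use only standard elliptic and parabolic estimates.

\section{Notations and preliminaries}

By scaling we assume $T^*=1$. Put $\alpha=a-ib$ and $L=\partial_t-\alpha\Delta$. Solutions of $Lh=0$ are called caloric. Let $\eta$ be a radial cut-off equal to $1$ on $B_1$ and supported in $B_2$, and let $\eta_c=\eta(\cdot/c)$.

With $u=\Sigma(w):=(2w,1-|w|^2)/(1+|w|^2)$, equation \eqref{LLG} becomes
\begin{equation}\label{weq}
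Lw+\mathsf N(w)=0,\qquad \mathsf N(w)=8\alpha\,\Gamma(w)\,\partial w\,\db w,\qquad \Gamma(w)=\frac{\bar w}{1+|w|^2}.
\end{equation}
Here $\partial=\partial_z$ and $\db=\partial_{\bar z}$, for an isometric complex coordinate $z$ of either orientation.

Fix $d\in(0,1/10)$ so that the balls $B_{10d}(q_j)$ are disjoint. Quantities attached to the $j$-th point are written without an index, also under $\sum_j$. Thus
\[
k=k_j,\quad T=T_j,\quad \omega^*=e^{i\gamma_j^*},\quad z=\overline{\iota_j(x-q_j)},\quad \tau=T-t,\quad \rho=(|z|^2+|\tau|)^{1/2}.
\]
Then $\Sigma(p/z)=Q_{\arg p}W(\iota_j(x-q_j)/|p|)$. Degrees of polynomials in $(z,\bar z,\tau)$ are parabolic, so $\tau$ has degree two. We write $|P|$ for the largest modulus of a coefficient of $P$.

\begin{lemma}\label{l:poly}
There are caloric polynomials $\Pi_{j,i}$, $0\le i<k_j$, and harmonic polynomials $h_j$ such that, with $\db$ taken in the coordinate at $q_l$,
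\[
\db\Pi_{j,i}(q_l,t)=\delta_{jl}(T_j-t)^i,\qquad h_j(q_l)=\delta_{jl},\qquad\nabla h_j(q_l)=0 .
\]
\end{lemma}
\begin{proof}
Let $k_*=\max k_l$. By Hermite interpolation choose a polynomial $h_j$, holomorphic in the $j$-th coordinate $z$, with $h_j=\delta_{jl}+O(|x-q_l|^{2k_*+2})$ at each $q_l$. Put $\Pi^0=\bar z^{i+1}z^ih_j$. Then $\Delta^{i+2}\Pi^0=0$, so $\sum_{n\le i+1}(-\alpha\tau)^n\Delta^n\Pi^0/n!$ is caloric. Its gradient vanishes at $q_l$ for $l\ne j$. At $q_j$, the number $\db\Delta^n\Pi^0=4^n\partial^n\db^{n+1}\Pi^0$ is nonzero only for $n=i$. It remains to normalize.
\end{proof}

Let $\ep>0$ be a small parameter. Set
\[
D=2+\max(\deg\Pi_{j,i},\deg h_j),\quad \nu=\frac1{10k_*D},\quad \Lambda=\ln\frac1\ep,\quad R=\ep^{-\nu},\quad \varpi=(\langle x\rangle^{-1}+R^{-1})^D .
\]
Note that $|\nabla^i\varpi|\les\varpi$ uniformly in $R$. Let $\mathsf E_0$ be the complex span of the functions $\eta_R\Pi_{j,i}(\cdot,0)$. Its complex dimension is $\sum k_j$.

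For $0<\tau\le1$ define the reference scales
\[
\ell=2\Lambda+(2k-1)\ln\frac1\tau,\quad \mu=\ep\Lambda^{\frac1{2k-1}}\ell^{-\frac{2k}{2k-1}},\quad \la=\tau^k\mu,\quad \delta=\frac\la{\sqrt\tau},\quad \sigma=\ell^{1/4}\delta .
\]
Since $\delta\ge\ep\tau^{k-1/2}\ell^{-2}$, direct computation gives
\begin{equation}\label{scales}
\int_0^\tau\mu\,\frac{d\tau'}{\tau'}=\ell\mu,\quad \dot\la=-\frac{k\la}\tau\Big(1+\frac2\ell\Big),\quad \ln\frac\tau{\la^2}=\ell+O(\ln\ell),\quad \ep\sqrt\tau+\delta^{1-2\nu}\les\delta^{10\nu}.
\end{equation}
For $\tau\sim1$ we have $\delta\sim\ep/\Lambda$ at every point $q_j$. For $t<T$ put
\[
m=|z|^2+\la^2,\qquad r=|z|+\la,\qquad \varrho=d\sqrt\tau,\qquad \chi=\frac{z^2}m,\qquad \VV=\frac{8\alpha\la^2}{zm}.
\]
For $t\ge T$ put $r=\rho$, $\chi=1$, and let all cut-offs at scale $\varrho$ vanish. We write $|h|_n=\sum_{i\le n}r^i|\nabla^ih|$.

For $s\in\{1,\frac12,\frac14,\dots\}$ define, within the time interval $(0,1)$,
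\[
A_s=\{|z|<3d,\ s<\rho<4s\},\qquad I_s=\{t:s^2<\tau<4s^2\},\qquad \mathsf C_s=\{t\in I_s,\ |z|<5\la\},
\]
and $\Omega=(\R^2\setminus\bigcup_j B_{2d}(q_j))\times(0,1)$. On $A_s$ we have $\tau\sim s^2$ where $|z|\le8\varrho$, and $r\sim s$ where $|z|\ge\varrho/4$ or $t\ge T$.

In an estimate on $A_s$, $I_s$ or $\mathsf C_s$, the weights $\la,\mu,\ell,\delta,\sigma$ are evaluated at $\tau=s^2$. They change by a bounded factor when $s$ is doubled, so we pass to slightly larger regions without comment. Constants do not depend on $\ep$ or $s$, and $o(1)$ refers to $\ep\to0$.

Finally, for $z\neq0$,
\begin{equation}\label{conj}
z^2(Lh-\VV\db h)=(\partial_t+\alpha H)(z^2h),\qquad H\Phi:=-4m^2\partial(m^{-2}\db\Phi)=-\Delta\Phi+\frac{8\bar z}m\db\Phi .
\end{equation}

\section{Gluing system}\label{s:glue}

\subsection{Ansatz and error analysis}
The unknowns are a global function $v$ and, for each $j$, functions $p(t)$, $\xi(t)$ and $\varphi(z,t)$, with $\varphi$ supported in $|z|\le4\la$. For $t\ge T$ we set $p=\varphi=\dot\xi=0$. The vector $\xi$ is identified with a complex number through $z$. We look for $u$ in the form
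\begin{equation}\label{ansatz}
u(\Psi_t(x),t)=\Sigma(w),\qquad w=v+\sum_j\eta_\varrho\frac p\zeta,\qquad \zeta=z-\frac\varphi p,\qquad \Psi_t(x)=x+\sum_j\eta_{4d}(z)\xi(t).
\end{equation}
On $|z|<4d$ the change of variables replaces $L$ by $L'=L-\dot\xi\cdot\nabla$. Elsewhere it changes the coefficients of \eqref{weq} by $O(|\xi|)$ and adds a drift of size $O(|\dot\xi|)$, both smooth and compactly supported in $x$.

Let $\mathcal F$ be the left side of the transformed equation, multiplied by $\zeta^2/z^2$ near each $q_j$. Its linear part is defined, for $z\ne0$, by
\[
\LL=L\mathbf w+\sum_j\eta_\varrho\Big(\frac{\omega^*\la\dot\xi}{z^2}-\VV\db\mathbf w\Big),\qquad \mathbf w=v+\sum_j\Big(\eta_\varrho\frac pz+\frac\varphi{z^2}\Big),
\]
and we put $\NN=\mathcal F-\LL$. With $\mathsf n=p+v\zeta$, substitution gives on $|z|\le\varrho$
\begin{align}
z^2\mathcal F&=\zeta^2L'v+z\dot p+p\dot\xi+L'\varphi-\frac{2\dot p}p\varphi\notag\\
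&\quad+\frac{8\alpha}{|\mathsf n|^2+|\zeta|^2}\Big[\big((\bar\zeta+\bar{\mathsf n}v)\partial\zeta+\bar{\mathsf n}\zeta\,\partial v\big)\db\varphi+\bar{\mathsf n}\zeta(\zeta^2\partial v-p\,\partial\zeta)\db v\Big],\label{Fcore}\\
z^2\LL&=z^2Lv+z\dot p+\omega^*\la\dot\xi+L\varphi+\frac{8\alpha}m\big[\bar z\,\db\varphi-\la^2z\,\db v\big].\label{Lcore}
\end{align}
The terms singular at $\zeta=0$ cancel because $\bar{\mathsf n}p-|\mathsf n|^2-|\zeta|^2=-\zeta(\bar{\mathsf n}v+\bar\zeta)$. Moreover, $-z^2\mathcal F/\mathsf n^2$ is the left side of the equation for $1/w=\zeta/\mathsf n$. Hence $\mathcal F=0$ is equivalent to \eqref{LLG}, also at the pole.

\subsection{Weighted topologies}
An element $\x$ of $X$ consists of $v$ and, for each $j$, of $(P,\varphi,p,\xi)$. Here $P$ is a polynomial of degree at most $2k-1$ with
\begin{equation}\label{vanish}
\db P(0,t)\equiv0 .
\end{equation}
Write $\hat v=v-P$. The norm $\|\x\|_X$ is the least $C$ such that, for all $j$ and $s$,
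\begin{align}
&\|\varpi v\|_{(L^\infty H^2\cap L^2H^3)(\Omega)}+|P|+\sup|\xi|\le C\ep,\tag{X1}\\
&\|r^{-1}|\hat v|_2\|_{L^\infty_tL^2_x(A_s)}\le C\delta^{1-2\nu},\tag{X2}\\
&\|(\la/r)^\nu r^{-1}|\db\hat v|_2\|_{L^2(A_s)}\le C\sigma,\tag{X3}\\
&\||Lv|_1\|_{L^2(\mathsf C_s)}+\la^{-3}\||\varphi|_2\|_{L^\infty_tL^2_x(\mathsf C_s)}+\la^{-4}\||\varphi|_3\|_{L^2(\mathsf C_s)}\le C\sigma,\tag{X4}\\
&\|\dot p\|_{L^2(I_s)}+\|\dot\xi\|_{L^2(I_s)}\le C\sigma,\qquad |p|\le C\la .\tag{X5}
\end{align}
We also put $|\x|_p=\max_j\sup_{t<T}|p/\la|$ and $[\x]=\max_j\sup_{t<T}|p/\la-\omega^*|$.

An element of $Y$ is a function $f$ together with polynomials $S$ of degree at most $2k-3$, one for each $j$ (so $S=0$ if $k=1$). Its norm is
\[
\|f\|_Y=\ep^{-1-\nu}\Big(\|\varpi f\|_{L^2H^1(\Omega)}+\sum_j|S|\Big)+\sup_{j,s}\frac{\|f-S\|_s}\sigma,\qquad \|h\|_s:=\|(r/\la)^\nu|\chi h|_1\|_{L^2(A_s)}.
\]
On $A_s$ we have $1\les(r/\la)^\nu\les\delta^{-\nu}$. We shall use the elementary bound
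\begin{equation}\label{Vbound}
\|\eta_\varrho\VV h\|_s\les\|(\la/r)^{2-\nu}r^{-1}|h|_1\|_{L^2(A_s)}.
\end{equation}

\subsection{The nonlinear terms}
\begin{prop}\label{p:non}
Fix $C_0$. For small $\ep$, the map $\NN$ is $C^\infty$ from $\{\|\x\|_X<C_0,\ [\x]<1/4\}$ to $Y$, and
\[
\|\NN(\x)\|_Y\les o(1)+[\x],\qquad \|\NN'(\x)\mathbf y\|_Y\les(o(1)+[\x])\|\mathbf y\|_X+|\mathbf y|_p .
\]
\end{prop}

\begin{proof}
On a spatial ball $B$ of radius comparable to $r$, let $\langle h\rangle_n=r^{-1}\||h|_n\|_{L^2(B)}$. By the Sobolev inequalities, $\langle\cdot\rangle_2$ is an algebra norm which controls $L^\infty$, and $\langle gh\rangle_1\les\langle g\rangle_1\langle h\rangle_2$. From (X1), (X2), \eqref{scales} and \eqref{vanish},
\begin{equation}\label{loc}
\langle v\rangle_2=o(1),\qquad\langle\hat v\rangle_2\les\delta^{1-2\nu},\qquad r\langle\nabla v\rangle_1\les\delta^{10\nu},\qquad\langle\db P\rangle_2\les\ep r .
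\end{equation}
Call $h$ \emph{negligible} if $\|h\|_s\les\delta^\nu\sigma$.

The polynomial $S$ attached to $\NN(\x)$ is the Taylor polynomial of $\mathsf N(P)$ of degree $2k-3$. Then $|S|\les\ep^3$ and $\|\mathsf N(P)-S\|_s\les\delta^{-\nu}\ep^3s^{2k}\les\ep s\,\ell^2\delta^{1-\nu}$, which is negligible. It remains to estimate $\NN-\mathsf N(P)$ on $A_s$, and $\NN$ on $\Omega$.

\emph{The region $|z|<5\la$.} Here $\|\mathsf N(P)\|_s\les\ep^3\la s$ is negligible. By \eqref{Fcore} and \eqref{Lcore},
\[
\frac{z^2\NN}{\la^2}=\frac{\zeta^2-z^2}{\la^2}Lv-\dot\xi\cdot\frac{\zeta^2\nabla v+\nabla\varphi}{\la^2}-\frac{2\dot p\varphi}{p\la^2}+\frac{p-\omega^*\la}{\la^2}\dot\xi+\frac1\la\Big(\mathsf a_1\db v+\mathsf a_2\frac{\db\varphi}{\la^2}\Big).
\]
The coefficients $\mathsf a_i$ are smooth in $(z/\la,p/\la,v,\varphi/\la^2)$ and affine in $(\la\partial v,\partial\varphi/\la)$. They vanish for $p=\omega^*\la$ and $v\equiv\varphi\equiv0$. Hence $\langle\mathsf a_i\rangle_1\les\langle v\rangle_2+\sigma+[\x]$. By (X3)--(X5) and \eqref{loc}, the first three terms are negligible, and the others are $O((o(1)+[\x])\sigma)$.

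\emph{The region $4\la\le|z|\le\varrho$.} Here $w=v+p/z$, and
\begin{align}
\NN-\mathsf N(P)&=8\alpha\Gamma(w)\partial v\,\db\hat v+8\alpha\big(\Gamma(w)\partial v-\Gamma(P)\partial P\big)\db P-\dot\xi\cdot\nabla v\label{mid}\\
&\quad-\frac{8\alpha}{z^2}\big(p\,\Gamma(w)-\omega^*\la\,\Gamma(\omega^*\la/z)\big)\db v+\frac{p-\omega^*\la}{z^2}\dot\xi .\notag
\end{align}
By \eqref{loc}, (X3) and (X5), the first and third terms have norm $O(\delta^{8\nu}\sigma)$. The second satisfies $\langle\cdot\rangle_1\les\ep\delta^{1-2\nu}/r$. Summing over the $O(\ell)$ dyadic values of $r$ gives the norm $O(\ep s\,\ell\,\delta^{1-3\nu})$. These three terms are therefore negligible.

The coefficient of $\db v$ in the fourth term satisfies $\langle\cdot\rangle_2\les(\langle v\rangle_2+[\x])\la/r^2$. Its product with $\db\hat v$ is $O((o(1)+[\x])\sigma)$ by (X3), since $2\nu\le1$. Its product with $\db P$ is $O(\ep s\la\delta^{-\nu})$, which is negligible. The last term is $O([\x]\sigma)$.

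\emph{The rest of $A_s$.} Here $r\sim s$, and $w$ satisfies the same bounds (X2), (X3) and \eqref{loc} as $v$. The function $\NN-\mathsf N(P)$ is the first line of \eqref{mid}, with $v$ replaced by $w$, plus $\eta_\varrho(\VV\db w-\omega^*\la\dot\xi/z^2)$. The added terms carry a factor $\la/r\sim\delta$, so all terms are negligible.

\emph{The region $\Omega$.} Here $w=v$, and $\|v\|_{H^2}\les\ep R^D$ on unit balls. Hence $\|\varpi\mathsf N(v)\|_{L^2H^1}\les\ep^3R^{2D}$. The terms produced by $\Psi_t$ are $O(\ep^2)$, because $\|\xi\|_{L^\infty}+\|\dot\xi\|_{L^2}\les\ep$. Both bounds are $o(\ep^{1+\nu})$.

Each term above is a bounded multilinear expression. Its coefficients are smooth functions of arguments that are uniformly bounded in the algebra norms $\langle\cdot\rangle_2$; differences such as $\Gamma(w)-\Gamma(P)$ are written by Taylor's formula with integral remainder. Thus $\NN$ is $C^\infty$. Differentiation replaces one factor by its variation, which obeys the same bound multiplied by $\|\mathbf y\|_X$. The only exception is the factor $p/\la-\omega^*$, whose variation is at most $|\mathbf y|_p$. This gives the second estimate.
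\end{proof}

\section{Linear theory for the outer problem}\label{s:out}

Let $\Theta(z,\tau)=(4\pi\alpha\tau)^{-1}e^{-|z|^2/(4\alpha\tau)}$ be the fundamental solution of $L$. Put
\[
K(z,t)=-(\partial_\tau^{k-1}\db\Theta)(z,T-t)\quad(t<T),\qquad
\II[g](t)=\frac{(-\tau)^{k-1}}{(k-1)!}\int_t^T\!\!\int_{|z|<2\varrho(t)}gK\,dx\,dt' .
\]
Then $K_t+\alpha\Delta K=0$, and since $a>0$,
\begin{equation}\label{K}
|K|\les\min(\rho^{-2k-1},|z|\tau^{-k-1}),\qquad 4\pi\alpha\,\partial K(0,t)=\frac{(-1)^{k-1}k!}{4\alpha\tau^{k+1}} .
\end{equation}
We use the scale invariant norm
\[
\|h\|_{(s)}=\sum_{i\le2}s^{i-1}\|\nabla^ih\|_{L^\infty_tL^2_x(A_s)}+\sum_{i\le3}s^{i-2}\|\nabla^ih\|_{L^2(A_s)} .
\]

\begin{prop}\label{p:out}
Let $g$ and polynomials $S$ of degree at most $2k-3$ satisfy, for all $j$ and $s$,
\begin{equation}\label{ghyp}
\|\varpi g\|_{L^2H^1(\Omega)}+|S|\le\ep/\Lambda,\qquad\|g-S\|_{L^2(A_s)}+s\|\nabla(g-S)\|_{L^2(A_s)}\le\delta .
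\end{equation}
There is $\x_{\rm out}=(v,P,0,0,0)$, linear in $(g,S)$, such that $v(\cdot,0)\in\mathsf E_0$, \eqref{vanish} holds, and {\rm(X1), (X2), (X4)} hold with $C\les1$. The trace $\beta(t)=\db v(q_j,t)$ satisfies
\begin{gather}
\|\beta+\II[g-S]\|_{L^2(I_s)}\les\delta,\label{trace}\\
\|(\la/r)^\nu r^{-1}|\db\hat v-\eta_\varrho\beta|_2\|_{L^2(A_s)}\les\ell\delta^{1+\nu},\label{hold}\\
\Big\|\LL\x_{\rm out}-g+\sum_j\eta_{\varrho/2}\VV\beta\Big\|_Y=o(1).\label{Lout}
\end{gather}
If the functions $\eta_Rh_j$ are added to $\mathsf E_0$, one can also arrange that $P(0,T)=0$ for each $j$.
\end{prop}

\begin{proof}
We first reduce to $S=0$. Choose a polynomial of degree at most $2k-1$ whose image under $L$ is $S$, and cut it off to a fixed small neighborhood of $(q_j,T)$. Subtracting the image of this function from $g$ leaves a source which satisfies \eqref{ghyp}, up to a constant, with $S=0$.

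Now let $Lv=g$ and $v(\cdot,0)=0$. By a smooth partition of unity, write $g$ as a sum of pieces $g_{s'}$ supported in $\{s'/2<\rho<2s'\}$, for small dyadic $s'$ at each point, and of a piece which vanishes near all the points. For the latter we use energy estimates with the weight $\varpi$.

The solution $v_{s'}$ with source $g_{s'}$ satisfies $\|v_{s'}\|_{(s)}\les\delta(s'^2)$ for $s\sim s'$, by rescaled energy estimates. Since $\|g_{s'}\|_{L^1}\les s'^2\delta(s'^2)$, its derivatives of parabolic order $n$ are bounded by
\[
C\delta(s'^2)s'^{-n}\quad(\rho\le s'/4),\qquad C\delta(s'^2)s'^2\rho^{-2-n}e^{-c|z|^2}\quad(\rho\ge4s').
\]
It follows that $\varpi v$ is $O(\ep/\Lambda)$ in $L^\infty H^2\cap L^2H^3$ away from the points. At the $j$-th point, all pieces not attached to it behave like a single piece with $s'\sim1$.

Let $P_{s'}$ be the Taylor polynomial of $v_{s'}$ at $(q_j,T)$ of degree $2k-1$, and let $P_{s'}^{\rm top}$ be its homogeneous part of that degree. The coefficients of degree $n$ are $O(\mu(s'^2)s'^{2k-1-n})$. By \eqref{scales}, $P=\sum P_{s'}$ converges and $|P|\les\ep$. On $A_s$ write
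\[
v-P=\sum_{s'>16s}(v_{s'}-P_{s'})+\sum_{s'\le16s}\big(v_{s'}-(P_{s'}-P^{\rm top}_{s'})\big)-\sum_{s'\le16s}P^{\rm top}_{s'} .
\]
In the norm $\|\cdot\|_{(s)}$, the first sum is $\les\sum\mu(s'^2)s^{2k}/s'\les\delta$. The second is $\les\sum\mu(s'^2)s's^{2k-2}\les\delta$, and the third is $\les\ell\delta$. Thus
\begin{equation}\label{vs}
\|\hat v\|_{(s)}\les\ell\delta .
\end{equation}
Next,
\[
\db P_{s'}^{\rm top}(0,t)=\frac{(-\tau)^{k-1}}{(k-1)!}\iint_{t'<T}g_{s'}K .
\]
For $t\in I_s$, the sum of these terms over $s'\le16s$ differs from $\II[g](t)$ by an integral over $\rho\sim s$. By \eqref{K} this difference is $O(\la/\tau)$. Since $\|\db h(0,\cdot)\|_{L^2(I_s)}\les\|h\|_{(s)}$, we obtain \eqref{trace} with $\db\hat v(0,\cdot)$ in place of $\beta$.

The function $\db P(0,t)$ is a combination of $1,\tau,\dots,\tau^{k-1}$. We achieve \eqref{vanish} at all points by subtracting from $v$ a combination of the $\eta_R\Pi_{j,i}$ with coefficients $O(\ep)$, and from each $P$ the corresponding Taylor polynomial. In the same way the $\eta_Rh_j$ give $P(0,T)=0$. By Lemma \ref{l:poly} this does not change $\db\hat v(0,t)$, which now equals $\beta$. Estimate \eqref{vs} is preserved because $\ep s^{2k}\les\ell\delta$. The cut-off $\eta_R$ creates an error supported in $|x|\ge R$, whose $Y$-norm is $O(\ep^{-\nu}R^{-2})=o(1)$.

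The bounds (X1), (X2) and (X4) now follow from \eqref{vs} and \eqref{ghyp}. By \eqref{vs} and the embedding $H^2\subset C^{1/2}$, we have $|\db\hat v-\beta|\les(r/s)^{1/2}\mathsf g(t)$ for $|z|\le2\varrho$, with $\|\mathsf g\|_{L^2(I_s)}\les\ell\delta$. Together with the embedding $H^1\subset L^4$ applied to $\nabla^2\hat v$, this gives \eqref{hold}. Finally, \eqref{Lout} follows from \eqref{Vbound}, \eqref{hold}, $|\db P|_1\les\ep r$ and $\|\beta\|_{L^2(I_s)}\les\ell\delta$.
\end{proof}

\section{Reduced equations}\label{s:red}

\subsection{The non-local term}
Define
\[
\BB[p](t)=-\frac{k\tau^{k-1}}{4\alpha}\int_t^T\frac{p(t')}{(T-t')^{k+1}}\,dt' .
\]
By \eqref{scales}, for each fixed $c\ge0$,
\begin{equation}\label{Bb}
\|p\|_{L^2(I_s)}\le s\,\ell^{-c}\la\ \text{ for all }s\quad\Longrightarrow\quad|\BB[p]|\les\ell^{1-c}\la/\tau .
\end{equation}

\begin{lemma}\label{l:dip}
Let $w_1=\eta_\varrho(V+p/z)$, where $V\in L^2H^2\cap H^1L^2$ and $p\in H^1$, locally in $t<T$. Suppose that $Lw_1=G+G_1$ for $z\ne0$, with $G$ and $G_1$ supported in $|z|\le2\varrho$. Suppose also that $|p|\les\la$ and that, for all $s$,
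\[
\|G\|_{L^2(I_s\times\C)}+s^{-2}\|\eta_\varrho V\|_{L^2(I_s\times\C)}\les\delta,\qquad\|zG_1\|_{L^2(I_s;L^1)}\les s^2\delta^{1+\nu/2}.
\]
Then $\|\II[G]-\BB[p]\|_{L^2(I_s)}\les\delta$.
\end{lemma}
\begin{proof}
In distributions, $\Delta(1/z)=4\pi\partial\delta_0$, where $\delta_0$ is the Dirac mass. Therefore
\[
\frac d{dt}\int w_1K=\int(G+G_1)K+4\pi\alpha\,p\,\partial K(0,t).
\]
By \eqref{K}, the function $\int w_1K$ has $L^2(I_s)$ norm $O(s\mu)$. In particular it tends to zero along a sequence $t\to T$. Integrate from $t$ to $T$ and multiply by $(-\tau)^{k-1}/(k-1)!$. By \eqref{K}, the last term gives $-\BB[p]$. The boundary term is $O(\delta)$ in $L^2(I_s)$. The term with $G_1$ is at most $C\tau^{k-1}\sum_{s'\le s}(\mu\delta^{\nu/2})(s'^2)\les\la/\tau$.
\end{proof}

\subsection{A right inverse of the linearized operator}
The next result is proved in Section \ref{s:in}.

\begin{prop}\label{p:in}
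Fix $j$. Let $f$ be supported in $\{|z|\le\varrho,\ t<T\}$, with $\|f\|_s\le\sigma$ for all $s$. There are $\x_{\rm in}=(\eta_\varrho V,0,\varphi,p,\xi)$ and a function $G$ supported in $|z|\le2\varrho$, both linear in $f$, such that $V(\cdot,0)=\varphi(\cdot,0)=0$ and
\begin{gather}
\|\x_{\rm in}\|_X\les1,\qquad\|\LL\x_{\rm in}-f-G\|_Y=o(1),\label{in1}\\
\|G\|_{L^2(A_s)}+s\|\nabla G\|_{L^2(A_s)}+\|\II[G]-\BB[p]\|_{L^2(I_s)}\les\delta,\label{in2}\\
|p|\les\ell^{-3/4}\la,\qquad\Big\|p+\int_t^T\frac1{\pi\ell}\int f\,\frac{z^2\bar z}{m^2}\,dx\,dt'\Big\|_{L^2(I_s)}\les s\,\ell^{-5/4}\la .\label{in3}
\end{gather}
One may impose either $\xi(0)=0$ or $\xi(T)=0$.
\end{prop}

\begin{prop}\label{p:inv}
For small $\ep$ there is a linear map $\mathcal R:Y\to X$ with
\[
\LL\mathcal Rf=f,\qquad\|\mathcal Rf\|_X\les\|f\|_Y,\qquad|p|\les\ell^{-3/4}\la\,\|f\|_Y,\qquad\varphi(\cdot,0)=0 .
\]
It can be normalized in either of two ways:
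\begin{enumerate}
\item[(A)] $v(\cdot,0)\in C_c^\infty$, and $\xi(T)=0$, $P(0,T)=0$ for each $j$;
\item[(B)] $v(\cdot,0)\in\mathsf E_0$, and $\xi(0)=0$ for each $j$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathbf B$ be the space of $N$-tuples $\beta$ with finite norm $\sup_{j,s}\sigma^{-1}\|\beta\|_{L^2(I_s)}$. Let $\|f\|_Y+\|\beta\|_{\mathbf B}\le1$. For each $j$, apply Proposition \ref{p:in} to $\eta_{\varrho/2}(f-S+\VV\beta)$. Then apply Proposition \ref{p:out} to
\[
g=f-\sum_j\big(\eta_{\varrho/2}(f-S)+G\big),
\]
and denote the resulting trace by $\tilde\beta=\mathcal K\beta+\mathcal K_1f$.

The function $(1-\eta_{\varrho/2})(f-S)$ is supported where $r\sim s$. It satisfies the second bound in \eqref{ghyp} with $\delta^\nu\sigma$ in place of $\delta$, so its image under $\II$ is $O(\la/\tau)$. By \eqref{trace} and \eqref{in2},
\[
\|\tilde\beta-\BB[p]\|_{\mathbf B}\les\Lambda^{-1/4}.
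\]
Also $\int\eta_{\varrho/2}\VV z^2\bar zm^{-2}dx=4\pi\alpha+O(\delta^2)$. Hence \eqref{in3} and \eqref{Bb} show that $\mathcal K_1:Y\to\mathbf B$ is bounded, and that
\[
\|\mathcal K-\mathcal K_0\|_{\mathbf B\to\mathbf B}\les\Lambda^{-1/4},\qquad\mathcal K_0\beta:=\BB\Big[-\int_t^T\frac{4\alpha\beta}\ell\,dt'\Big].
\]

Let $\mathbf B_\infty\subset\mathbf B$ have the norm $\sup|\beta|/(\tau^{k-1}\ell^{1/4}\mu)$. By \eqref{Bb}, $\mathcal K_0$ maps $\mathbf B$ boundedly into $\mathbf B_\infty$. Suppose $\|\beta\|_{\mathbf B_\infty}\le1$. Since $\ell^{-3/4}\mu$ increases with $\tau$, we have $|\int_t^T4\beta/\ell|\le\frac4k\tau^k\ell^{-3/4}\mu$, and therefore
\[
|\mathcal K_0\beta|\le\tau^{k-1}\int_0^\tau\ell^{-3/4}\mu\,\frac{d\tau'}{\tau'}=\frac{\tau^{k-1}\ell^{1/4}\mu}{1+\frac34(2k-1)}\le\frac47\,\tau^{k-1}\ell^{1/4}\mu .
\]
So $I-\mathcal K_0$ has a uniformly bounded inverse on $\mathbf B$, and the same is true of $I-\mathcal K$ for small $\ep$.

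Choose $\beta=(I-\mathcal K)^{-1}\mathcal K_1f$, so that $\tilde\beta=\beta$, and let $\mathcal R_0f=\x_{\rm out}+\sum_j\x_{\rm in}$. Since $\beta\in\mathbf B$, \eqref{hold} gives (X3) for $\x_{\rm out}$. Thus $\mathcal R_0$ is bounded. By \eqref{Lout} and \eqref{in1}, $\|\LL\mathcal R_0-I\|_{Y\to Y}=o(1)$. We take $\mathcal R=\mathcal R_0(\LL\mathcal R_0)^{-1}$.
\end{proof}

\subsection{First approximation}
\begin{prop}\label{p:app}
There is a linear map $\omega\in\C^N\mapsto\x_0(\omega)\in X$ with $p=\omega_j\la$, $\varphi=\xi=0$, $P(0,T)=0$ and $v(\cdot,0)\in C_c^\infty$, such that
\[
\|\x_0(\omega)\|_X\les|\omega|,\qquad\|\LL\x_0(\omega)\|_Y=o(1)|\omega| .
\]
\end{prop}
\begin{proof}
By linearity, let $\omega$ be the $j$-th unit vector. Put $V=\frac{\dot\la}{4\alpha}\bar z\ln(m/\tau)$. Then $\dot\la/z-\alpha\Delta V=\dot\la\la^4/(zm^2)$. Hence $L(\eta_\varrho(V+\la/z))=G+G_1$, where
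\[
G=\eta_\varrho V_t+[L,\eta_\varrho](V+\la/z),\qquad G_1=\eta_\varrho\frac{\dot\la\la^4}{zm^2}.
\]
These explicit functions satisfy the hypotheses of Lemma \ref{l:dip}. Moreover $G$ satisfies \eqref{ghyp} up to a constant, $\|G_1\|_s\les\delta$, and $\eta_\varrho V$ satisfies (X2) and (X4). Let $\x_0$ be the sum of $(\eta_\varrho V,0,0,\la,0)$ and the outer solution with source $-G$.

By \eqref{scales}, $\BB[\la]=\ell\dot\la/(4\alpha)+O(\la/\tau)$. So \eqref{trace} and Lemma \ref{l:dip} give $\|\beta-\ell\dot\la/(4\alpha)\|_{L^2(I_s)}\les\delta$ at $q_j$. At the other points, $\|\beta\|_{L^2(I_s)}\les\delta$. The large terms now cancel:
\[
\db V+\frac{\ell\dot\la}{4\alpha}=\frac{\dot\la}{4\alpha}\Big(\ln\frac m{\la^2}+\frac{|z|^2}m+\ell-\ln\frac\tau{\la^2}\Big),\qquad\ell-\ln\frac\tau{\la^2}=O(\ln\ell).
\]
With \eqref{hold}, this shows that the left side of (X3) for $\x_0$ is $O(\delta\ln\ell)=o(1)\sigma$. Finally, $\LL\x_0$ is the sum of $G_1$, the terms $-\eta_\varrho\VV\db\mathbf w$, and the error from $\eta_R$. All of them are $o(1)$ in $Y$, by \eqref{Vbound} and $|\db P|_1\les\ep r$.
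\end{proof}

By construction, the maps $\mathcal R$ and $\x_0$ also bound $v_t$ and $\varphi_t$ in $L^2H^1$ outside any neighborhood of the singular points.

\section{Completion of the construction}\label{s:end}

\subsection{Proof of Theorem \ref{thm1}}\label{ss:1}

\textbf{Step 1.} Take $\mathcal R$ with the normalization (A), and write $\omega^*$ also for the vector $(e^{i\gamma_j^*})_j$. For $\x=\x_0(\omega^*)+\mathcal Rf$, the equation $\mathcal F=0$ reads
\[
f=-\LL\x_0(\omega^*)-\NN(\x_0(\omega^*)+\mathcal Rf).
\]
We have $[\x]=|\mathcal Rf|_p\les\Lambda^{-3/4}\|f\|_Y$. By Propositions \ref{p:non} and \ref{p:app}, the right side has size $o(1)$ and Lipschitz constant $o(1)$ on the unit ball of $Y$. The contraction principle gives a solution $\x^*$, and
\begin{equation}\label{plim}
p=\la\big(\omega^*+O(\ell^{-3/4})\big).
\end{equation}

Define $u$ by \eqref{ansatz}, and put $\la_je^{i\gamma_j}=p$ and $x_j=q_j+\xi$. Then $u_0-U_\infty\in C_c^\infty$, and \eqref{plim} gives \eqref{rate}. By (X1) and (X2), $v(t)$ is $o(1)$ in $L^\infty\cap\dot H^1$. So are $\varphi/\la^2$ and the tails $(1-\eta_\varrho)p/z$. The translation $(v,\Sigma(w))\mapsto\Sigma(v+w)$ is smooth on $\C\times S^2$. This gives the bound on $\Phi_{\rm per}$ for small $\ep$, which we now fix.

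\textbf{Step 2.} We identify the singularities. This step uses only that $\x\in X$ solves $\mathcal F=0$ and that $p/\la$ has a nonzero limit $\omega$.

Away from the points $(q_j,T_j)$, the map $u$ is a strong solution of \eqref{LLG}. On a backward parabolic cylinder of radius $cr$, rescaled to unit size, $u$ is bounded in $L^\infty H^2$ by (X2) and (X4). During that time $\xi$ moves by $O(r\sigma)$. Parabolic regularity for \eqref{weq}, in the charts $w$ and $1/w$, gives
\begin{equation}\label{reg}
|\nabla^iu|\les r^{-i}\quad(i=1,2)\qquad\text{near }(q_j,T).
\end{equation}

By (X2), $v$ is continuous at $(q_j,T)$ with the value $c_j=P(0,T)$. Its energy on $B_s(q_j)$ tends to zero with $s$, uniformly for $|\tau|\le s^2$. Hence $v$ is continuous in time with values in $H^1\cap L^\infty$. Let $U_p=\Sigma(p/\zeta)$. By smoothness of the translation, the function
\[
\Sigma(v+p/\zeta)-\Sigma(c_j+p/\zeta)-\Sigma(v)+\Sigma(c_j)
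\]
is $O(|v-c_j||U_p-U_\infty|)$, and its gradient is $O(|\nabla v||U_p-U_\infty|+|v-c_j||\nabla U_p|)$. It therefore tends to zero in $H^1\cap L^\infty$ near $q_j$. Together with (X4), this gives the convergence required of a singularity of order $k$, with the bubble $\Sigma(c_j+\omega\la/z)$. The convergence of the gradient follows by interpolation with \eqref{reg}.

The energy identity holds between singular times. At a singular time the energy drops by $4\pi$ for each bubble and is continuous from the right. So the energy is non-increasing and $u_t\in L^2$. Cutting off small parabolic neighborhoods of the points shows that $u$ is a weak solution.

\textbf{Step 3.} We prove \eqref{fine}. Since $P(0,T)=0$, we have $|u-U^{[j]}|\les\rho^{1/2}$. Interpolation with \eqref{reg} gives $|\nabla(u-U^{[j]})|\les\rho^{1/4}/r\les\tau^{1/8}/\la$.

To estimate $\xi$, replace $\omega^*\la$ by $p$ and $\la^2$ by $|p|^2$ in $\LL$, $m$ and $H$, and write $m_p$ and $H_p$ for the results. This removes the terms with the factor $[\x]$ from the proof of Proposition \ref{p:non}. As now $\langle v\rangle_2\les\delta^{10\nu}$, all remaining terms there are negligible. Thus $\Phi_1=z^2\hat v+\varphi$ satisfies, on $|z|\le\varrho$,
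\[
(\partial_t+\alpha H_p)\Phi_1+\dot pz+p\dot\xi=z^2\big(f_1-LP-\mathsf N(P)\big),\qquad\|f_1\|_s\les\delta^\nu\sigma .
\]
Multiply by $\bar p\,\eta_{\varrho/2}m_p^{-2}$, and integrate over $\C$ and over a subinterval of $I_s$. The term $\dot pz$ vanishes by symmetry, and $p\dot\xi$ gives $\int(\pi+O(\delta^2))\dot\xi\,dt$. After integration by parts, the terms with $H_p$ and $\partial_t$ are $O(\la\ell^2\delta^{1-2\nu})$, by (X2)--(X5). The right side is $O(s\delta^\nu\sigma+\ep s^2\ell\la)$. Since $\xi(T)=0$, summation gives $|\xi|\les\la\delta^{\nu/2}$. This proves Theorem \ref{thm1}. \qed

\subsection{Proof of Theorem \ref{thm2}}
Constants may now depend on $\ep$.

\textbf{Step 1. A chart of $\mathcal D$.} Keep the diffeomorphism $\Psi_0$ of the solution $\x^*$ fixed. At $t=0$, the ansatz \eqref{ansatz} is a smooth map $(v,\varphi,p)\mapsto u\in\mathcal D$, where $v\in H^2(\R^2)$, $\varphi\in H_0^2(\{|z|<2\la\})$ and $p\in\C^N$. At the initial values of $\x^*$, its differential is
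\[
w'=v'+\sum_j(\eta_\varrho p'/z+\varphi'/z^2),\qquad\text{and}\qquad(1/w)'=-(z^2v'+zp'+\varphi')/\mathsf n^2\ \text{ near }z=0 .
\]
It is surjective already on $\{p'=0\}$. It is injective on
\[
\mathsf E=\{v'\in\mathsf E_0,\ \varphi'=0,\ p'\in\C^N\},\qquad\dim_\R\mathsf E=2\sum k_j+2N,
\]
because a polynomial that vanishes on an open set is zero. Choose a closed subspace $\mathsf H\subset\{p'=0\}$ such that the differential is an isomorphism on $\mathsf H\oplus\mathsf E$. Then $\mathsf H\oplus\mathsf E$ gives a chart of $\mathcal D$ centered at $u_0$.

Extend initial values $(v,\varphi)$ by the heat flow, cut off to a short initial time interval, and cut off $\varphi$ in space to keep its support in $|z|\le4\la$. This defines a bounded operator $\mathcal E$ into $X$, with $P=p=\xi=0$, such that $\LL\mathcal E$ is bounded into $Y$. Let $\x_1(\omega)$ be $\x_0(\omega)$ minus the extension of its initial value $(v(\cdot,0),0)$.

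\textbf{Step 2. A family of solutions.} Let $t_1<\dots<t_{n_*}$ be the distinct singular times, and let $t_0=0$. For small $\vartheta\in\R^{n_*}$, take as physical time
\[
\mathsf t(t)=t+\sum_i\vartheta_i\,\eta_c(t-t_i),
\]
where $c$ is so small that the supports are disjoint and lie in $(0,1)$. The equation acquires the term $(\mathsf t'-1)$ times its spatial part. This term vanishes near the singular times, so it is a smooth function of $(\x,\vartheta)$ with values in $Y$. Call the resulting equation $\mathcal F(\x,\vartheta)=0$.

Take $\mathcal R$ with the normalization (B), and put
\[
\x=\x^*+\x_1(\omega)+\mathcal Eh+\mathcal Rf,\qquad h\in\mathsf H,\quad\omega\in\C^N .
\]
At the origin, the derivative of $\mathcal F$ in $f$ is $I+\NN'(\x^*)\mathcal R$. It is invertible by Propositions \ref{p:non} and \ref{p:inv}. The implicit function theorem gives a smooth solution $f=f(h,\omega,\vartheta)$.

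We have $p/\la\to\omega^*+\omega_j$. By Step 2 of Subsection \ref{ss:1}, the corresponding solution has singularities of orders $k_j$, at the points $(q_j+\xi(T_j),\mathsf t(T_j))$. In the chart of Step 1 its initial datum is $(h,e(h,\omega,\vartheta))$, where $e$ is smooth with values in $\mathsf E$.

Suppose that $\partial_{(\omega,\vartheta)}e$ is injective at the origin. Then these data form, near $u_0$, a submanifold of codimension $\dim_\R\mathsf E-2N-n_*=2\sum k_j-n_*$, and the theorem follows.

\textbf{Step 3. Injectivity.} Let $(\omega',\vartheta')$ lie in the kernel. Let $u^\varsigma$ be the solution with parameters $(0,\varsigma\omega',\varsigma\vartheta')$, and let primes denote derivatives at $\varsigma=0$. Away from the singular points, $Z=\partial_\varsigma u^\varsigma|_{\varsigma=0}$ solves the linearized equation, and $Z(0)=0$. In terms of the covariant derivative $\nabla^u$ along $u$, that equation is
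\[
\nabla_t^uZ=(a-b\,u\wedge)\nabla^u_l\nabla^u_lZ+O(|\nabla u|^2|Z|).
\]
Since $\|Z\|_{L^4}^2\les\|Z\|_{L^2}\|\nabla^uZ\|_{L^2}$, between singular times we get
\begin{equation}\label{Z}
\frac d{dt}\|Z\|_{L^2}^2\les\|\nabla u\|_{L^4}^4\|Z\|_{L^2}^2 .
\end{equation}

We argue by induction on $i$. Assume that $Z=0$ before $t_{i-1}$ and that $\vartheta_l'=0$ for $l<i$. Near $t_{i-1}$, the field $Z$ is then the variation of $\Sigma(w)$ minus $\Psi'\cdot\nabla u$. It is continuous in time with values in $L^2$ away from the singular points. By (X2), its $L^2$ norm near those points is uniformly small. Hence $Z(t)\to0$ in $L^2$ as $t\downarrow t_{i-1}$. Summing (X2) over $s$ also shows that $\nabla u\in L^4(\R^2\times(t_{i-1},t))$ for $t<t_i$. So \eqref{Z} gives $Z=0$ before $t_i$.

Let $T_j=t_i$, and put $\mathcal J^\varsigma(t)=\int\eta_d(x-q_j)|\nabla u^\varsigma|^4dx$. Since $\x'\in X$, the bounds (X1), (X2), (X4) and (X5) give, for $t$ close to $t_i$,
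\[
\mathcal J^0(t)\sim\la^{-2},\qquad\big|\partial_\varsigma[\mathcal J^\varsigma(t+\varsigma\vartheta_i')]_{\varsigma=0}\big|\les\la^{-2}.
\]
As $Z=0$, this says that $|\vartheta_i'\,\partial_t\ln\mathcal J^0|\les1$. But $\mathcal J^0\to\infty$, so $\vartheta_i'=0$.

On the annulus $5\la<|z|<6\la$, the identity $Z=0$ now reads
\[
v'+p'/z+\xi'p/z^2-\xi'\cdot\nabla v=0 .
\]
Put $z=\la y$ and let $t\to t_i$. By (X2) and \eqref{loc},
\[
\Big\|P'(0,T)+\frac{\omega_j'}y+\frac{\xi'}\la\frac{\omega^*}{y^2}\Big\|_{L^2(5<|y|<6)}\Big/\Big(1+\frac{|\xi'|}\la\Big)\longrightarrow0 .
\]
The functions $1$, $y^{-1}$ and $y^{-2}$ are orthogonal on the annulus. Therefore $\xi'/\la\to0$ and $\omega_j'=0$. This completes the induction and the proof of Theorem \ref{thm2}. \qed

\section{Linear theory for the inner problems}\label{s:in}

We prove Proposition \ref{p:in}. Let $\|\cdot\|$ be the norm of $L^2(\C)$, and let $(\Phi_1,\Phi_2)=\int\Phi_1\bar\Phi_2\,m^{-2}$. Put $F=z^2f$ and $\mathsf f(t)=\|(r/\la)^\nu F/m\|$, so that $\|\mathsf f\|_{L^2(I_s)}\les\sigma$.

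\subsection{Energy estimates}
For a large constant $M$, let $\Phi$ be the solution with $\Phi/m\in L^2$ of
\begin{equation}\label{damp}
\Phi_t+\alpha H\Phi+\frac M\tau\Phi=F\quad\text{in }\C\times(0,T),\qquad\Phi(\cdot,0)=0 .
\end{equation}
Put $\psi=\db\Phi/m$. The operator $H$ is symmetric for $(\cdot,\cdot)$, and $(H\Phi,\Phi)=4\|\psi\|^2$. Since $|m_t|\les m/\tau$, testing with $\Phi$ and with $H\Phi$ gives
\[
\frac d{dt}\|\Phi/m\|^2+\frac M\tau\|\Phi/m\|^2\les\tau\mathsf f^2,\qquad
\frac d{dt}\|\psi\|^2+\frac M\tau\|\psi\|^2+\frac a4\|H\Phi/m\|^2\les\mathsf f^2 .
\]
Fix $M$, independent of $\ep$, so that the integrating factor $(\tau/\tau')^M$ dominates the polynomial variation of all our weights. Then
\begin{equation}\label{E1}
\sup_{I_s}\big(s^{-1}\|\Phi/m\|+\|\psi\|\big)+\|H\Phi/m\|_{L^2(I_s\times\C)}\les\sigma .
\end{equation}

We have $H\Phi/m=-4(\partial-\bar z/m)\psi$. Integration by parts gives
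\[
\|(\partial-\bar z/m)\psi\|^2=\|(\db+z/m)\psi\|^2+2\|\la\psi/m\|^2 .
\]
Also $|\nabla|\psi||\le|(\partial-\bar z/m)\psi|+|(\db+z/m)\psi|$. The logarithmic Hardy inequality in the plane therefore yields
\begin{equation}\label{hardy}
\|(\la/r)^\nu\psi/r\|\les\Big\|\frac\psi{r\ln(2+r/\la)}\Big\|\les\|\nabla|\psi|\|+\|\la\psi/m\|\les\|H\Phi/m\| .
\end{equation}

The function $g=\db\Phi$ solves $Lg+8\alpha\db(\bar zg/m)+Mg/\tau=\db F$. Let $\mathcal Q$ be a backward parabolic cylinder of radius $cr$ in the region $|z|\le8\varrho$, truncated at $t=0$. After rescaling, the coefficients on $2\mathcal Q$ are bounded in $C^\infty$. Interior energy estimates give
\begin{equation}\label{int}
\|r^{-1}|\psi|_2\|_{L^2(\mathcal Q)}+\||\psi|_1\|_{L^\infty_tL^2_x(\mathcal Q)}\les\|\psi/r\|_{L^2(2\mathcal Q)}+\||F/m|_1\|_{L^2(2\mathcal Q)} .
\end{equation}
Multiply by $(\la/r)^\nu$, square, and sum over a covering with bounded overlap. By \eqref{E1} and \eqref{hardy}, on the set $\{t\in I_s,\ |z|\le6\varrho\}$,
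\begin{equation}\label{E2}
\|(\la/r)^\nu r^{-1}|\psi|_2\|_{L^2}+\|(\la/r)^\nu|\psi|_1\|_{L^\infty_tL^2_x}\les\sigma .
\end{equation}

\subsection{Extraction of the parameters}
Define
\[
\varphi=\eta_{2\la}\Big(\frac1{\pi z}*(\eta_\la\db\Phi)\Big).
\]
The $L^2$ bounds for the Cauchy transform give
\begin{equation}\label{phi}
\||\varphi|_{n+1}\|\les\la^3\||\psi|_n\|_{L^2(B_{2\la})},\qquad n=0,1,2 .
\end{equation}
With \eqref{E2}, this proves the bounds on $\varphi$ in (X4).

The function $\Phi-\varphi$ is holomorphic in $B_\la$. Let $a_0+a_1z$ be its linear Taylor polynomial, and define $V$, $p$ and $\dot\xi$ by
\begin{equation}\label{dec}
\Phi=a_0+a_1z\eta_{2\varrho}+z^2V+\varphi,\qquad p=a_1-\int_t^T\frac{Ma_1}{T-t'}\,dt',\qquad\omega^*\la\dot\xi=\dot a_0+\frac M\tau a_0 .
\end{equation}
The integral converges by \eqref{a1} below. The function $V$ lies in $H^1(\C)$ and is holomorphic in $B_\la$, and
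\begin{equation}\label{dbV}
\db V=(m\psi-\db\varphi)/z^2-a_1\db\eta_{2\varrho}/z .
\end{equation}

By \eqref{damp}, \eqref{E1}, \eqref{E2} and the interior estimate for $\db$, we have $\la^{-2}\||\Phi_t|_1\|_{L^2(\mathsf C_s)}\les\sigma$. The same holds for $\varphi_t$, because $\Phi\mapsto\varphi$ is an operator of order zero at scale $\la$, and the time derivatives of its cut-offs are $O(1/\tau)$. Cauchy's estimates for $\Phi-\varphi$ and $\Phi_t-\varphi_t$ in $B_\la$ then give
\begin{equation}\label{dots}
\|\dot a_1\|_{L^2(I_s)}+\|\dot\xi\|_{L^2(I_s)}+\||V_t|_1\|_{L^2(\mathsf C_s)}\les\sigma .
\end{equation}

\subsection{A logarithmic gain}
Let $\Phi^\perp$ be the projection of $\Phi$ orthogonal to the constants for $(\cdot,\cdot)$. Put $\mathsf y=\|\Phi^\perp/m\|^2$ and $\|V\|_*=\|V\|+\sqrt\tau\|\nabla V\|$. We claim that
\begin{equation}\label{coer}
\ell|a_1|^2+\|V\|_*^2\les\mathsf y+\tau\|\psi\|^2 .
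\end{equation}
Indeed, $\|V\|_{L^4}\les\tau^{-1/4}\|V\|_*$, so H\"older's inequality gives
\begin{equation}\label{orth}
\la|(z^2V,1)|+\|\la^2V/m\|\les\delta^{1/2}\|V\|_*,\qquad|(z^2V,z\eta_{2\varrho})|\les\|V\|_* .
\end{equation}
Furthermore $(1,1)=\pi/\la^2$, $(z\eta_{2\varrho},1)=0$, $\|z\eta_{2\varrho}/m\|^2=\pi\ell+O(\ln\ell)$ and $\|\varphi/m\|\les\la\|\psi\|$. Expanding \eqref{dec}, we find
\[
\|V\|^2+\ell|a_1|^2\les\mathsf y+|a_1|\|V\|_*+\delta^{1/2}\|V\|_*^2+\la^2\|\psi\|^2 .
\]
By \eqref{dbV} and $\|\nabla V\|=2\|\db V\|$, we also have $\|V\|_*\les\|V\|+|a_1|+\sqrt\tau\|\psi\|$. Since $\ell$ is large, \eqref{coer} follows.

Next we use the decay of $F$. We have $|(F,z)|\les\mathsf f$, and $|(F,z^2V)|\les\delta^\nu\mathsf f\|V\|_*$ by H\"older's inequality. With \eqref{coer} and \eqref{orth},
\[
|(F,\Phi^\perp)|\les\ell^{-1/2}\,\mathsf f\,(\mathsf y+\tau\|\psi\|^2)^{1/2}.
\]
Since $H1=0$, testing \eqref{damp} with $\Phi^\perp$ gives $\dot{\mathsf y}+M\mathsf y/\tau+a\|\psi\|^2\les\tau\mathsf f^2/\ell$. Integrating this and using \eqref{coer}, we obtain
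\begin{equation}\label{E0}
\sup_{I_s}\mathsf y^{1/2}+\|\psi\|_{L^2(I_s\times\C)}+s^{-1}\big\|\,\|V\|_*+\ell^{1/2}|a_1|\,\big\|_{L^2(I_s)}\les s\,\ell^{-1/2}\sigma .
\end{equation}
Where $r\sim s$, the source term in \eqref{int} is $O(\delta^\nu\sigma)$. So \eqref{int}, \eqref{E0} and elliptic estimates for \eqref{dbV} give
\begin{equation}\label{ann}
\||V|_3\|_{L^2(t\in I_s,\ \varrho\le|z|\le2\varrho)}\les s^2\ell^{-1/2}\sigma\le s^2\delta .
\end{equation}

\subsection{The equation for $p$}
Let $J=(\Phi,z\eta_{2\varrho})$. By \eqref{dec} and \eqref{orth},
\[
|J-\pi\ell a_1|\les|a_1|\ln\ell+\|V\|_*+\la\|\psi\| .
\]
Since $|J|\les(\ell\,\mathsf y)^{1/2}$, the estimates \eqref{E1}, \eqref{coer} and \eqref{E0} imply
\begin{equation}\label{a1}
\sup_{I_s}\big(\ell|a_1|+|J|+\|V\|_*\big)\les s\sigma,\qquad\|J-\pi\ell a_1\|_{L^2(I_s)}\les s^2\ell^{-1/2}\sigma .
\end{equation}
In particular $|p|\les s\sigma/\ell=\ell^{-3/4}\la$, and (X5) follows from \eqref{dots}.

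Now test \eqref{damp} with $z\eta_{2\varrho}$. The constant part of $\Phi$ drops out by symmetry, and we get
\[
\dot J+\frac M\tau J=(F,z)+O\big(\tau^{-1/2}\|\psi\|+\tau^{-1}\mathsf y^{1/2}\big).
\]
By \eqref{E0}, the error is $O(\ell^{-1/2}\sigma)$ in $L^2(I_s)$. Hence $\tilde a=J/(\pi\ell)$ satisfies $\dot{\tilde a}+M\tilde a/\tau=(F,z)/(\pi\ell)$, up to an error $O(\ell^{-3/2}\sigma)$ in $L^2(I_s)$. Integrate from $t$ to $T$, and replace $\tilde a$ by $a_1$ using \eqref{a1}. This yields \eqref{in3}.

\subsection{Conclusion of the proof of Proposition \ref{p:in}}
We first check the remaining bounds for $v=\eta_\varrho V$. Estimate (X3) follows from \eqref{dbV}, \eqref{E2}, \eqref{phi} and \eqref{ann}. The bound on $Lv$ in (X4) follows from (X3) and \eqref{dots}, and $\sup|\xi|\les\sum_ss\sigma\les\ep$. For (X2), the bound \eqref{a1} and the Sobolev embedding into $L^{2/\nu}$ give $\|\nabla V\|+\|V/r\|\les\delta^{-\nu}\sigma$. Local elliptic estimates and \eqref{E2} then give $\|r\nabla^2V\|_{L^2(B_{2\varrho})}\les\delta^{-\nu}\sigma\les\delta^{1-2\nu}$.

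On $|z|\le2\varrho$, let $\tilde w=V+p/z+\varphi/z^2$, so that $z^2\tilde w=\Phi-a_0+(p-a_1)z$. By \eqref{conj}, \eqref{damp} and \eqref{dec},
\begin{equation}\label{last}
L\tilde w-\VV\db\tilde w+\frac{\omega^*\la\dot\xi}{z^2}=f-\frac M\tau\Big(V+\frac\varphi{z^2}\Big).
\end{equation}
Define $G=-\frac M\tau\eta_\varrho V+[L,\eta_\varrho](V+p/z)$. The first two bounds in \eqref{in2} follow from \eqref{E0} and \eqref{ann}. By \eqref{last},
\[
\LL\x_{\rm in}-f-G=-\frac M\tau\frac\varphi{z^2}+\eta_\varrho\VV\,\db\big((1-\eta_\varrho)\tilde w\big).
\]
By \eqref{phi}, \eqref{Vbound} and \eqref{ann}, the right side has norm $\|\cdot\|_s\les\delta^{2-\nu}\sigma$. This proves \eqref{in1}.

Finally, let $G_1=L(\eta_\varrho(V+p/z))-G$. For $|z|\le4\la$ it equals $LV+\dot p/z+MV/\tau$. For $|z|>4\la$, \eqref{last} shows that it equals $f+\eta_\varrho(\VV\db V-\omega^*\la\dot\xi/z^2)$. The Cauchy--Schwarz inequality and the bounds above give
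\[
\|zG_1\|_{L^2(I_s;L^1)}\les(\la^2+s^2\delta^\nu+s\la)\,\sigma\les s^2\delta^{1+\nu/2}.
\]
Lemma \ref{l:dip} now gives the last bound in \eqref{in2}. \qed

\begin{thebibliography}{99}

\bibitem{BHK} J. B. van den Berg, J. Hulshof and J. R. King, \emph{Formal asymptotics of bubbling in the harmonic map heat flow}, SIAM J. Appl. Math. 63 (2003).

\bibitem{BW} J. B. van den Berg and J. F. Williams, \emph{(In-)stability of singular equivariant solutions to the Landau--Lifshitz--Gilbert equation}, European J. Appl. Math. 24 (2013).

\bibitem{CZ} A. P. Calder\'on and A. Zygmund, \emph{Local properties of solutions of elliptic partial differential equations}, Studia Math. 20 (1961).

\bibitem{CDY} K.-C. Chang, W. Y. Ding and R. Ye, \emph{Finite-time blow-up of the heat flow of harmonic maps from surfaces}, J. Differential Geom. 36 (1992).

\bibitem{CPM} C. Cort\'azar, M. del Pino and M. Musso, \emph{Green's function and infinite-time bubbling in the critical nonlinear heat equation}, J. Eur. Math. Soc. 22 (2020).

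\bibitem{DPW} J. D\'avila, M. del Pino and J. Wei, \emph{Singularity formation for the two-dimensional harmonic map flow into $S^2$}, Invent. Math. 219 (2020).

\bibitem{GH} B. Guo and M.-C. Hong, \emph{The Landau--Lifshitz equation of the ferromagnetic spin chain and harmonic maps}, Calc. Var. Partial Differential Equations 1 (1993).

\bibitem{JXYZ} J. Jendrej, J. Xu, X. Yuan and L. Zhao, \emph{Quantized slow blowup dynamics for the energy-critical Schr\"odinger map flow}, arXiv:2610.20313.

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. 193 (2013).

\bibitem{RS1} P. Rapha\"el and R. Schweyer, \emph{Stable blowup dynamics for the 1-corotational energy critical harmonic heat flow}, Comm. Pure Appl. Math. 66 (2013).

\bibitem{RS2} P. Rapha\"el and R. Schweyer, \emph{Quantized slow blow-up dynamics for the corotational energy-critical harmonic heat flow}, Anal. PDE 7 (2014).

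\bibitem{RSt} I. Rodnianski and J. Sterbenz, \emph{On the formation of singularities in the critical $O(3)$ $\sigma$-model}, Ann. of Math. 172 (2010).

\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985).

\bibitem{WYZZ} J. Wei, Z. Ye, X. Zeng and Q. Zhang, \emph{Co-existence of Type II blow-ups with multiple blow-up rates for five-dimensional heat equation with critical nonlinear boundary conditions}, arXiv:2404.11134.

\bibitem{WZZ} J. Wei, Q. Zhang and Y. Zhou, \emph{Finite-time singularity formations for the Landau--Lifshitz--Gilbert equation in dimension two}, arXiv:2210.05800.

\bibitem{XZ} J. Xu and L. Zhao, \emph{Blowup dynamics for smooth equivariant solutions to energy critical Landau--Lifschitz flow}, arXiv:2012.13879.

\bibitem{ZZ} L. Zhang and J. Zhao, \emph{Construction of blow-up solution for 5 dimensional critical Fujita type equation with different blow-up speed}, arXiv:2008.03890.

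\end{thebibliography}
\end{document}
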